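\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{para}[thm]{}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Lmin}{L_{\min}}
\newcommand{\Lmax}{L_{\max}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Supp}{Supp}

\title[Rational connectedness of log Fano threefolds]{Rational connectedness of log Fano threefolds in positive characteristic}
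\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a projective klt threefold pair $(X,\Delta)$ with $-(K_X+\Delta)$ nef and big, over an algebraically closed field of any positive characteristic, is rationally connected.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

The rational connectedness of smooth Fano varieties in characteristic zero goes back to Campana \cite{Cam} and Koll\'ar--Miyaoka--Mori \cite{KMM}. It was extended to klt log Fano pairs in \cite{Zha} and \cite{HM}. In characteristic $p$, the general results concern rational \emph{chain} connectedness. Gongyo, Li, Patakfalvi, Schwede, Tanaka and Zong proved it for projective globally $F$-regular threefolds when $p\geq 11$ \cite[Theorem 0.1]{GLP}. Gongyo, Nakamura and Tanaka proved it for klt log Fano threefolds when $p>5$ \cite[Theorem 1.5]{GNT}; see also \cite{OPT} for globally $+$-regular threefolds. Jovinelly, Lehmann and Riedl recently proved it for globally $F$-regular varieties of any dimension \cite[Theorem 1.1]{JLR}.

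For threefolds, we replace the chains by irreducible curves, with no assumption on $p$ or on Frobenius splittings.

\begin{thm}[Section \ref{s-main}]\label{main}
Let $k$ be an algebraically closed field of characteristic $p>0$. Let $(X,\Delta)$ be a projective klt pair of dimension three over $k$ such that $-(K_X+\Delta)$ is nef and big. Then $X$ is rationally connected. More precisely, for every $m$, any $m$ general points of $X$ lie on an irreducible rational curve.
\end{thm}

Every projective globally $F$-regular threefold has such a boundary $\Delta$ \cite[Theorem 4.3]{SS}. So Theorem \ref{main} contains the quoted theorems of \cite{GLP} and \cite{GNT}. We deduce it from the next statement, whose analogue for globally $F$-regular varieties is \cite[Theorems 1.2 and 1.3]{JLR}.

\begin{thm}[Section \ref{s-main}]\label{main-cover}
Let $(X,\Delta)$ be as in Theorem \ref{main}. Then there are a smooth projective threefold $Y$, a generically finite purely inseparable surjection $Y\to X$, and a morphism $f:B\to Y$ from a smooth projective curve such that $f^*T_Y$ is ample.
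\end{thm}

The klt assumption cannot be weakened to log canonical, as the cone over an abelian surface shows. Nor can one ask for separable rational connectedness, or take $Y\to X$ birational. Indeed, for $p=2$ a general sextic double solid $y^2=f_6$ is a terminal Fano threefold, and $\Omega^2$ of its resolution contains a big line bundle \cite[V.5]{Kol}.

One would like Theorem \ref{main} in all dimensions, and we do not prove this. Apart from resolution of singularities, the restriction comes from Section \ref{s-pos}. Proposition \ref{wp} uses regular minimal models of the fibers, and Lemma \ref{dagger} covers only the fibrations that arise for threefolds.

\begin{para}[Outline of the proof]
We do not use the minimal model program for threefolds. The irreducible rational curves come from Theorem \ref{jets}, which turns a curve of any genus with ample $f^*T_Y$ into rational curves through many general points. Its proof builds on the weighted jet method, which we learned from Chen and Tseng \cite{CT}; they attribute it to a recent proof of the Miyaoka--Mori criterion. To find the curve $f$ we prove the following trichotomy.

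\begin{thm}[Theorem \ref{tower}, Lemma \ref{curve} and Proposition \ref{fibers}]
Let $X$ be a normal projective threefold over $k$ with $K_X\cdot H^2<0$ for some ample divisor $H$. Then some finite purely inseparable extension of $k(X)$ has a smooth projective model $Y$ with one of the following properties.
\begin{enumerate}
\item $f^*T_Y$ is ample for some morphism $f$ from a smooth projective curve.
\item $Y$ maps onto a curve, and the geometric generic fiber is a smooth rational surface.
\item $Y$ maps onto a surface, and the geometric generic fiber is $\bP^1$.
\end{enumerate}
\end{thm}

The proof uses a tower of covers attached to foliations, in the spirit of \cite{She} and \cite{JLR}. The leaves are shown to be algebraic by a slope argument modelled on \cite{Bos}. In cases (2) and (3), the log Fano condition then forces the base to have a rational purely inseparable cover. As in \cite{Zha} and \cite{HM}, this rests on positivity of direct images. We obtain it from the trace of Frobenius, following the method of \cite{Pat}, \cite{Eji} and \cite{EP}.
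\end{para}

\section{Preliminaries}

We work over an algebraically closed field $k$ of characteristic $p>0$, and $q$ always denotes a power of $p$. Outside Section \ref{s-jets}, our base varieties have dimension at most three. We freely use projective resolutions and log resolutions for them \cite{CP1}, \cite{CP2}.

\begin{dfn}
A projective variety $X$ is \emph{$m$-rationally connected} if there are a variety $M$ and a morphism $\bP^1\times M\to X$ such that the induced map $(\bP^1)^m\times M\to X^m$ is dominant.
\end{dfn}

For $m=2$ this is rational connectedness. The property passes to the target of a dominant rational map.

\begin{para}[Slopes]
Let $Z$ be a normal projective variety of dimension $n$. A \emph{degree} on $Z$ is a nonzero function on Weil divisors of the form $\deg D=c\,D\cdot H^{n-1}$, where $c\in\bQ_{>0}$ and $H$ is a nef $\bQ$-Cartier divisor. A \emph{cover} of $Z$ is a finite purely inseparable surjection from a normal variety. We normalize degrees on covers so that pull-back preserves them. We write $Z^{1/q}$ for the normalization of $Z$ in $k(Z)^{1/q}$. It is abstractly isomorphic to $Z$, with all degrees divided by $q$.

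We ignore closed subsets of codimension at least two, and so call torsion-free sheaves \emph{bundles}. Let $E$ be a bundle on $Z$. For $q\gg0$, the Harder--Narasimhan factors of its pull-back to $Z^{1/q}$ are strongly semistable, and tensor products of strongly semistable bundles are strongly semistable. These are \cite[Theorems 2.7 and 6.1]{Lan}, applied on a resolution. We list the slopes of these factors, with multiplicity, as
\[
\Lmax(E)=\mu_1(E)\geq\dots\geq\mu_{\rk E}(E)=\Lmin(E),
\]
and call them the \emph{slopes} of $E$. They are unchanged by pull-back to a cover. We use the following standard facts.
\begin{itemize}
\item $\Lmax(E)=-\Lmin(E^\vee)$, and $\Lmin$ and $\Lmax$ are additive on tensor products.
\item If $E\to E'$ is nonzero, then $\Lmin(E)\leq\Lmax(E')$. If it is generically surjective, then $\Lmin(E)\leq\Lmin(E')$.
\item If $E$ is an extension of $E''$ by $E'$, then the sum of the $j$ largest slopes of $E$ is at most the corresponding sum for $E'\oplus E''$.
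\end{itemize}

Let $T^l(E)$ be the degree $l$ part of the quotient of $\Sym E$ by the $p$-th powers of linear forms. It is a quotient of $E^{\otimes l}$, and symmetrization embeds it in $E^{\otimes l}$ (cf.\ \cite{Sun}). So its slopes lie between $l\Lmin(E)$ and $l\Lmax(E)$. The bundle $\Sym^mE$ is filtered by the bundles $\Sym^j(F^*E)\otimes T^l(E)$ with $pj+l=m$. By induction,
\begin{equation}\label{sym}
\Lmax(\Sym^mE)\leq m\Lmax(E).
\end{equation}
\end{para}

\begin{lem}\label{filt}
Let $\pi:Y'\to Y$ be a cover of degree $p^c$ with $k(Y')^p\subseteq k(Y)$, and let $\cG$ be a bundle on $Y'$. Then $\pi^*\pi_*\cG$ has a filtration with quotients $\cG\otimes T^l(\Omega_{Y'/Y})$ for $0\leq l\leq c(p-1)$.
\end{lem}

\begin{proof}
Where both varieties are smooth, $\cO_{Y'}$ locally has a $p$-basis over $\cO_Y$ \cite{KN}. Filter by the powers of the ideal of the diagonal in $Y'\times_YY'$.
\end{proof}

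\begin{para}[Foliations]\label{fol}
Put $\delta(Y)=\deg T_Y$ and $\mu_i(Y)=\mu_i(T_Y)$. A \emph{foliation} is a saturated subsheaf $\cF\subseteq T_Y$ closed under brackets and $p$-th powers. Its field of constants $k(Y)^{\cF}$ defines a quotient $Y\to Y/\cF$ of degree $p^{\rk\cF}$, with relative cotangent bundle $\cF^\vee$. The \emph{cover attached to $\cF$} is $\pi:Y'=(Y/\cF)^{1/p}\to Y$. There is an exact sequence
\begin{equation}\label{eke}
0\to\cK\to T_{Y'}\to\pi^*\cF\to0,\qquad \cK=\Omega_{Y'/Y}^\vee,\qquad F^*\cK\cong\pi^*(T_Y/\cF);
\end{equation}
see \cite{Eke} or \cite[Section 2]{JLR}. Thus the slopes of $\cK$ are those of $T_Y/\cF$ divided by $p$, and
\begin{equation}\label{delta}
\delta(Y')=\delta(Y)-(1-1/p)\deg(T_Y/\cF).
\end{equation}
\end{para}

\section{Weighted jets and rational curves}\label{s-jets}

This section proves the following criterion. The harmonic sum in Step 1 and the passage from jets to polynomials in Step 3 are the ideas we take from the method in \cite{CT}.

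\begin{thm}\label{jets}
Let $Y$ be a smooth projective variety of dimension $n$. Let $f:B\to Y$ be a morphism from a smooth projective curve with $f^*T_Y$ ample. Then $Y$ is $m$-rationally connected for every $m$.
\end{thm}

\begin{proof}
After composing $f$ with a power of Frobenius, we may assume that $f^*T_Y(-b)$ is globally generated for some $b\in B$. A general section of a globally generated bundle of rank at least two on $B$ vanishes nowhere. So $f^*\Omega_Y$ has a full flag of subbundles whose successive quotients have degrees $-e_1,\dots,-e_n$, with all $e_i\geq1$.

Embed $Y$ in $\bP^N$, where it is cut out by forms of degree at most $\rho$. Put $A=f^*\cO(1)$ and $K=k(B)$.

\smallskip
\emph{Step 1: the algebra of jets.}
Let $U$ be the set of nonzero vectors in the total space of $A^{\oplus(N+1)}$ that define a point of $Y$. It is a $\mathbb G_m$-bundle over $Y\times B$, and $f$ gives a section of $U\to B$. The conormal bundle of this section contains $f^*\Omega_Y$, with trivial quotient. Put $e_{n+1}=0$.

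Fix a large integer $d$ and put $w=\rho d$. Consider the jets of $U/B$ modulo $t^{w+1}$ that are based on the section. Let $\cA=\bigoplus_l\cA_l$ be the $\cO_B$-algebra of functions on these jets, graded by rescaling $t$.

Locally on $B$, choose relative \'etale coordinates $x_1,\dots,x_{n+1}$ vanishing on the section, where $x_1,\dots,x_n$ come from $Y\times B$ and are adapted to the flag. Then $\cA$ is the polynomial algebra on the coefficients $x_{i,j}$ of $t^j$ in $x_i(t)$, for $1\leq j\leq w$. The variable $x_{i,j}$ has weight $j$. Order the variables first by $j$ and then by $i$, and order monomials lexicographically.

A change of coordinates replaces $x_{i,j}$ by a unit times $x_{i,j}$, plus a polynomial in smaller variables. So the monomial order gives a global filtration of each $\cA_l$ by subbundles. The quotient belonging to $\prod x_{i,j}^{a_{i,j}}$ is a line bundle of degree $-\sum a_{i,j}e_i$.

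For a finitely generated graded $\cA$-module $\cM$ with $\cM_K\neq0$, set
\[
R_\cM(z)=\sum_l(\rk\cM_l)z^l,\qquad D_\cM(z)=\sum_l(\deg\cM_l)z^l,
\]
\[
\tau(\cM)=\limsup_{z\to1^-}\frac{-(1-z)D_\cM(z)}{R_\cM(z)}.
\]
Here the degree of a torsion sheaf is its length. Both series converge for $0<z<1$, since ranks and degrees grow polynomially. For a homogeneous prime $\fp\subset\cA_K$, let $\cA/\fp$ be the image of $\cA$ in $\cA_K/\fp$, and put $\tau(\fp)=\tau(\cA/\fp)$. The filtration gives $D_\cA=-R_\cA\sum_{i,j}e_iz^j/(1-z^j)$, so
\[
\tau(0)=\sum_{i=1}^n\sum_{j=1}^w\frac{e_i}{j}.
\]

\smallskip
\emph{Step 2: an upper bound.}
Fix coordinates at the generic point of $B$. We claim that for every $\fp$ there is a set $I$ of variables, algebraically independent over $K$ modulo $\fp$, such that
\begin{equation}\label{upper}
\tau(\fp)\leq\sum_{x_{i,j}\in I}\frac{e_i}{j}.
\end{equation}
Call a monomial standard if it is not the leading monomial of an element of $\fp$. In the induced filtration of $(\cA/\fp)_l$, a standard monomial contributes its line bundle, and any other monomial contributes a torsion sheaf. Torsion only increases the degree.

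The standard monomials form a finite disjoint union of sets $x^b\cdot\{\text{monomials in }I\}$. Each such $I$ is algebraically independent modulo $\fp$, because all monomials in $I$ are standard. On such a set the ratio $-(1-z)D/R$ tends to $\sum_Ie_i/j$. The ratio for $\cA/\fp$ is at most a weighted average of these ratios, which proves \eqref{upper}.

\smallskip
\emph{Step 3: cutting down to polynomials.}
Let $s\in H^0(B,\cA_j\otimes A)$, with $j\geq1$, be nonzero modulo $\fp$. Let $\cM$ be the cokernel of the injection $s:(\cA/\fp)(-j)\otimes A^{-1}\to\cA/\fp$. Then
\[
R_\cM=(1-z^j)R_{\cA/\fp},\qquad D_\cM=(1-z^j)D_{\cA/\fp}+(\deg A)z^jR_{\cA/\fp}.
\]
Hence $\tau(\cM)=\tau(\fp)-(\deg A)/j$.

By Noetherian induction, $\cM$ has a finite filtration in which each quotient is either $\cO_B$-torsion, or a shift of some $\cA/\fq$ twisted by a line bundle on $B$. These primes $\fq$ contain $\fp$ and $s$. Shifts and twists do not change $\tau$. Averaging as in Step 2, we find such a $\fq$ with $\tau(\fq)\geq\tau(\fp)-(\deg A)/j$.

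Let $y_0,\dots,y_N$ be the coordinates of $U$. The coefficient $y_{a,j}$ of $t^j$ in $y_a(t)$ is a section of $\cA_j\otimes A$. Starting from the zero ideal, we cut successively by all $y_{a,j}$ with $d<j\leq w$, skipping those already in the prime. We obtain a prime $\fp$ containing all of them, with
\begin{equation}\label{lower}
\tau(\fp)\geq\tau(0)-(N+1)(\deg A)\log\rho .
\end{equation}

Let $\Lambda$ be the fraction field of $\cA_K/\fp$. The polynomials $\sum_{j\leq d}y_{a,j}t^j\in\Lambda[t]$ do not all vanish at $t=0$, and they satisfy the equations of $Y$ modulo $t^{w+1}$. After substitution these equations have degree at most $\rho d=w$, so they hold exactly. We get a morphism $\varphi:\bP^1_\Lambda\to Y$. For $i\leq n$, the first $w$ Taylor coefficients of $x_i\circ\varphi$ are the images of the $x_{i,j}$.

\smallskip
\emph{Step 4: the curve passes through $m$ general points.}
Write $x(t)=(x_i\circ\varphi)_{i\leq n}=\sum_{j\geq1}c_jt^j$ with $c_j\in\Lambda^n$, and let $t_1,\dots,t_m$ be indeterminates. The field $\Lambda$ is finitely generated over $k$. So it suffices to show that, for $d\gg0$, the $nm$ entries of $x(t_1),\dots,x(t_m)$ are algebraically independent over $K(t_1,\dots,t_m)$.

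Suppose not, and let $x(t_h)$ be the first vector at which a dependence appears. The field $K_1=K(t_a,x(t_a):a<h)$ has transcendence degree at most $c=(n+1)m$ over $K$. There is a nonzero polynomial $P$ over $K_1$ with $P(t,x(t))=0$. For $j\geq1$, take the nonzero polynomial
\[
P(t,\ c_1t+\dots+c_{j-1}t^{j-1}+t^j\xi),\qquad \xi=(\xi_1,\dots,\xi_n),
\]
divide it by the largest possible power of $t$, and set $t=0$. The result is a nonzero polynomial in $\xi$ that vanishes at $c_j$. Therefore $K(c_1,\dots,c_j)$ has transcendence degree at most $(n-1)j+c$ over $K$.

So for each $j\leq w$, the set $I$ in \eqref{upper} omits at least $j-c$ of the variables $x_{i,j'}$ with $i\leq n$ and $j'\leq j$. Since $e_i\geq1$ for $i\le n$, it follows that
\[
\tau(0)-\tau(\fp)\geq\sum_{j=c+1}^w\frac1j .
\]
For $d\gg0$ this contradicts \eqref{lower}.
\end{proof}

\section{Foliations and purely inseparable covers}

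In this section $X$, $Y$ and $Z$ are normal projective varieties of dimension $n\leq3$, each equipped with a degree. The use of the Cartier connection in the first lemma follows \cite[Section 3]{JLR}.

\begin{lem}\label{descent}
Suppose that $\gamma=\mu_r(Y)-\mu_{r+1}(Y)>0$. Then one of the following holds.
\begin{enumerate}
\item There is a foliation $\cF\neq T_Y$ with $\Lmax(T_Y/\cF)\leq-\gamma$. In particular $\mu_n(Y)\leq-\gamma$.
\item There is a subbundle $\cF\subset T_Y$ with slopes $\mu_1(Y),\dots,\mu_r(Y)$, whose quotient has the remaining slopes. It is a foliation if $\mu_{r+1}(Y)<\min\{2\mu_r(Y),p\mu_r(Y)\}$.
\end{enumerate}
\end{lem}

\begin{proof}
For $e\gg0$, let $\mathcal D\subset F^{e*}T_Y$ be the Harder--Narasimhan term of rank $r$. The Cartier connection induces a linear map
\[
T_Y\to\mathcal Hom(\mathcal D,F^{e*}T_Y/\mathcal D),
\]
whose target has $\Lmax=-p^e\gamma$. The kernel is a foliation, because the connection is integrable and has zero $p$-curvature. If the map is nonzero, then (1) holds. Otherwise $\mathcal D$ descends to $F^{(e-1)*}T_Y$, and we repeat the argument. If (1) never occurs, we arrive at $\cF\subset T_Y$. Under the last inequality, the linear maps $\wedge^2\cF\to T_Y/\cF$ and $F^*\cF\to T_Y/\cF$ given by brackets and $p$-th powers vanish by slopes.
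\end{proof}

Call the cover attached to a foliation $\cF\neq T_Y$ a \emph{negative step} if $\Lmax(T_Y/\cF)\leq0$. We allow $\cF=0$. Let $\cN(Z)$ be the set of covers obtained from $Z$ by finitely many negative steps, including $Z$ itself. By \eqref{delta}, a negative step does not decrease $\delta$.

\begin{lem}\label{almostnef}
If $\delta$ is bounded above on $\cN(Z)$, then for every $\epsilon>0$ there is $Y\in\cN(Z)$ with $\mu_n(Y)\geq-\epsilon$.
\end{lem}

\begin{proof}
Let $\eta>0$, and choose $Y\in\cN(Z)$ with $\delta(Y)$ within $\eta/2$ of the supremum. By \eqref{delta}, no foliation $\cF\neq T_Y$ has $\Lmax(T_Y/\cF)<-\eta$. Taking $\cF=0$ gives $\mu_1(Y)\geq-\eta$. For $1\leq r<n$ we have
\[
\mu_{r+1}(Y)\geq p\min\{\mu_r(Y),0\}-\eta,
\]
since otherwise either case of Lemma \ref{descent} would give such a foliation. Hence $\mu_n(Y)\geq-(1+p+\dots+p^{n-1})\eta$.
\end{proof}

\begin{dfn}
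For a cover $\pi$, let $\ell(\pi)$ be the supremum of $\Lmin(\cG)-\Lmin(\pi_*\cG)$ over all nonzero bundles $\cG$ on its source. Put
\[
\lambda(Z)=\limsup_{q\to\infty}\ \ell(Z^{1/q}\to Z).
\]
\end{dfn}

\begin{lem}\label{lambda}
We have $0\leq\lambda(Z)<\infty$ and $\lambda(Z^{1/q})=\lambda(Z)/q$. If $\lambda(Z)>0$, then some cover $Y$ of $Z$ has $\delta(Y)>0$.
\end{lem}

\begin{proof}
The function $\ell$ is nonnegative, as $\cG$ is a quotient of $\pi^*\pi_*\cG$. It is subadditive under composition. It is finite by Lemma \ref{filt}, since any cover is a composition of covers of that kind. The same lemma shows that $\ell=0$ for a negative step, and that
\[
\ell(Y^{1/q}\to Y)\leq\sum_{i\geq1}\frac{n(p-1)}{p^i}\max\{\mu_1(Y),0\}=n\max\{\mu_1(Y),0\}.
\]
Let $Y\in\cN(Z)$ be dominated by $Z^{1/q_0}$. In the factorization $Z^{1/qq_0}\to Y^{1/q}\to Y\to Z$, the first map has $\ell=\ell(Z^{1/q_0}\to Y)/q$, which tends to zero. Hence $\lambda(Z)\leq n\max\{\mu_1(Y),0\}$.

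If $\delta\leq0$ on $\cN(Z)$, then Lemma \ref{almostnef} gives $Y$ with $\mu_1(Y)\leq(n-1)\epsilon$ for any $\epsilon>0$, so $\lambda(Z)=0$. The formula for $\lambda(Z^{1/q})$ follows by rescaling degrees.
\end{proof}

\begin{thm}\label{tower}
Suppose that the degree on $X$ is defined by an ample divisor $H$, and that $\delta(X)>0$. Then either some cover $Y$ of $X$ has $\mu_n(Y)>0$, or there are a cover $Y$ of $X$ and a field $k\subset K_0\subset K=k(Y)$ with the following properties.
\begin{enumerate}
\item $K/K_0$ is a regular extension of transcendence degree $r$, with $0<r<n$.
\item Let $Y_e$ be the normalization of $Y$ in $K\cdot K_0^{1/p^e}$. Then $\inf_e\mu_r(Y_e)>0$ and $\liminf_e\mu_n(Y_e)\geq0$.
\item A finite subset of $K$ that is linearly independent over $K_0$ stays so over $K_0K^{p^e}$ for $e\gg0$.
\item Let $\rho_e:Y\to Y^{[e]}$ be the normal quotient with function field $K_0K^{p^e}$. Then $\Lmax(\rho_{e*}\cO_Y(D))\leq\deg D$ for every Weil divisor $D$ and every $e$.
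\end{enumerate}
Moreover, each pair $(Y_e,K_0^{1/p^e})$ has the same four properties.
\end{thm}

\begin{proof}
\emph{Step 1: the choice of $r$.}
Let $Y$ be a cover of $X$ with $\delta(Y)>0$. Apply bend and break \cite[II.5.8]{Kol} to a general complete intersection curve in $Y$. It gives a rational curve $R$ with $1\leq H\cdot R\leq2n(\deg H)/\delta(Y)$, where we take $H$ Cartier. So $\delta$ is bounded above on the covers of $X$.

Put $\nu(Y)=\max\{-\mu_n(Y),0\}$. Call $r$ admissible if, for every $\eta>0$, some cover $Y$ has $\mu_r(Y)>0$ and $\nu(Y)\leq\eta\mu_r(Y)$. On $\cN(X)$ we have $\mu_1\geq\delta(X)/n$, so $r=1$ is admissible by Lemma \ref{almostnef}. Let $r$ be the largest admissible integer. If $r=n$ we are done. Otherwise $r+1$ is not admissible, so there is $C\geq1$ with
\begin{equation}\label{gap}
\mu_{r+1}(Y)\leq C\nu(Y)\qquad\text{for every cover $Y$ of $X$.}
\end{equation}
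Fix a cover $Y=Y_0$ such that $\mu=\mu_r(Y_0)>0$ and $\nu=\nu(Y_0)\leq\mu/(8nC)$.

\smallskip
\emph{Step 2: the tower.}
We construct covers $Y_i$ with
\begin{equation}\label{ind}
\nu(Y_i)\leq\nu/p^i,\qquad\mu_r(Y_i)\geq\mu-2nC\nu\sum_{j=1}^ip^{-j}\geq\tfrac34\mu .
\end{equation}
Given $Y_i$, the inequalities \eqref{gap} and \eqref{ind} give $\mu_r(Y_i)-\mu_{r+1}(Y_i)>\nu(Y_i)$. So we are in case (2) of Lemma \ref{descent}, and get a foliation $\cF_i$ of rank $r$. Let $Y_{i+1}$ be the attached cover, and let $\cK_i\subset T_{Y_{i+1}}$ be as in \eqref{eke}.

By \eqref{eke}, $\nu(Y_{i+1})\leq\nu/p^{i+1}$. By \eqref{gap}, the $n-r$ smallest slopes of $Y_{i+1}$ then lie in $[-\nu/p^{i+1},C\nu/p^{i+1}]$, as do all slopes of $\cK_i$. Therefore
\begin{equation}\label{two}
\sum_{j\leq r}\mu_j(Y_{i+1})\geq\deg\cF_i-\frac{2nC\nu}{p^{i+1}},\qquad
\sum_{j<r}\mu_j(Y_{i+1})\leq\deg\cF_i-\mu_r(Y_i).
\end{equation}
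The second inequality comes from comparing \eqref{eke} with the split extension. Subtracting gives \eqref{ind} for $i+1$.

We also have $\cF_{i+1}\cap\cK_i=0$. Otherwise the image of $\cF_{i+1}$ in the pull-back of $\cF_i$ would have rank less than $r$. This would give $\deg\cF_{i+1}\leq nC\nu+\deg\cF_i-\mu_r(Y_i)$. With \eqref{two} we would get $\mu_r(Y_i)\leq3nC\nu\leq\frac38\mu$, contrary to \eqref{ind}.

\smallskip
\emph{Step 3: the field $K_0$.}
Put $L_i=k(Y_i)^{p^i}$. Then $K=L_0\supset L_1\supset\cdots$, with $[L_i:L_{i+1}]=p^r$ and $L_i\supseteq K^{p^i}$. Define $K_0=\bigcap_iL_i$.

The foliations $\cK_i$ and $\cF_{i+1}$ have fields of constants $k(Y_i)$ and $k(Y_{i+2})^p$. Since $\cK_i\cap\cF_{i+1}=0$, these two fields generate $k(Y_{i+1})$. This says that $L_{i+1}=L_i^pL_{i+2}$, and so $L_1=K^pL_e$ for all $e\geq1$.

Let $t_1,\dots,t_r$ be a $p$-basis of $K$ over $L_1$. Then $K=K^pL_e(t_1,\dots,t_r)$, and iterating gives $K=L_e(t_1,\dots,t_r)$. As $[K:L_e]=p^{re}$, we find
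\[
K\otimes_{L_e}K=K[u_1,\dots,u_r]/(u_1^{p^e},\dots,u_r^{p^e}),\qquad u_j=1\otimes t_j-t_j\otimes1 .
\]

For a finite subset of $K$, the dimension of the space of linear relations over $L_e$ is nonincreasing in $e$. Once it is constant, the reduced echelon basis of that space no longer depends on $e$, so its entries lie in $K_0$. Thus linear independence over $K_0$ implies linear independence over $L_e$ for $e\gg0$.

It follows that $K\otimes_{K_0}K$ embeds in $K[[u_1,\dots,u_r]]$. Hence $K\otimes_{K_0}\overline K$ is a domain, and $K/K_0$ is regular. Its transcendence degree is $\dim\Omega_{K/K_0}\geq\dim\Omega_{K/L_1}=r$.

\smallskip
\emph{Step 4: the transcendence degree is $r$.}
For now, let $Y^{[e]}$ denote the normal quotient of $Y$ with function field $L_e$. It is abstractly $Y_e$, with degrees multiplied by $p^e$. Under this identification $\Omega_{Y^{[i]}/Y^{[i+1]}}$ is $\cF_i^\vee$, so it has rank $r$ and $\Lmax\leq-p^i\mu/2$. By repeated use of Lemma \ref{filt}, $\rho_e^*\rho_{e*}\cO_Y(D)$ has a filtration with quotients
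\[
\cO_Y(D)\otimes\bigotimes_{i<e}T^{l_i}\big(\rho_i^*\Omega_{Y^{[i]}/Y^{[i+1]}}\big).
\]
Give this quotient the weight $v=\sum l_ip^i$. Its slopes are at most $\deg D-v\mu/2$, which gives the bound in (4). By base $p$ expansion, the quotients of weight $v$ have total rank equal to the number of $a\in\{0,\dots,p^e-1\}^r$ with $\sum a_j=v$.

Take $D=mH$, and let $h_m$ be the dimension of the $K_0$-span of $H^0(Y,mH)$ in $K$. For $e\gg0$, Step 3 shows that these sections generate a subsheaf of $\rho_{e*}\cO_Y(mH)$ of rank $h_m$. This subsheaf has nonnegative degree. So, in the induced filtration of its pull-back, the average weight is at most $2m(\deg H)/\mu$. At least half of its rank then lies in weights at most twice this number, and
\[
h_m\leq2\big(1+4m(\deg H)/\mu\big)^r .
\]
As $H$ is ample, $K/K_0$ has transcendence degree at most $r$. This proves (1).

Finally, $L_e\supseteq K_0K^{p^e}$, and both fields have index $p^{re}$ in $K$. So they are equal, and our $Y_e$ and $Y^{[e]}$ are those of the statement. Now (2) follows from \eqref{ind}, and (3) from Step 3. For the last assertion, apply Steps 3 and 4 to the part of the tower starting at $Y_e$.
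\end{proof}

\begin{lem}\label{curve}
Suppose that the degree on $Y$ is defined by an ample divisor and that $\mu_n(Y)>0$. Let $Y'\to Y$ be a resolution. Then $f^*T_{Y'}$ is ample for some morphism $f:B\to Y'$ from a smooth projective curve.
\end{lem}

\begin{proof}
Pull the degree back to $Y'$. Exceptional divisors have degree zero, so $\mu_n(Y')=\mu_n(Y)$. Let $P=\operatorname{Proj}\Sym(\Omega_{Y'}^{\oplus n})$, with tautological class $\xi$. Choose an ample divisor $A$ on $Y'$ with $\xi+A$ ample.

If $\xi$ were pseudo-effective, then $a\xi+A$ would be big for every $a\geq1$. So $\Sym^{am}(\Omega_{Y'}^{\oplus n})(mA)$ would have a nonzero section for some $m>0$. By \eqref{sym} this forces $a\mu_n(Y')\leq\deg A$, which fails for large $a$.

A divisor that is not pseudo-effective is negative on some covering family of irreducible curves (\cite{BDPP}; see \cite[Theorem 2.22]{FL} for characteristic $p$). Let $B$ be the normalization of a general member of such a family for $\xi$. The tautological map $\cO_P(-\xi)^{\oplus n}\to T_{Y'}|_P$ is an isomorphism on a dense open set. So $T_{Y'}|_B$ contains a direct sum of line bundles of positive degree with torsion quotient, and is therefore ample.
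\end{proof}

\section{Positivity of direct images}\label{s-pos}

Let $g:W\to Z$ be a surjective morphism of smooth projective varieties, with $1\leq\dim Z<\dim W\leq3$ and generic fiber $W_\eta$. Suppose that $Z$ has a degree. Suppose also that we are given a homomorphism $\deg:\operatorname{Pic}W\to\bQ$ that is nonnegative on effective divisors. We consider the condition
\begin{equation}\tag{$\dagger$}
\Lmin(g_*\cO_W(D))\leq\deg D\qquad\text{whenever }g_*\cO_W(D)\neq0 .
\end{equation}
In the next proposition, nothing is assumed about the geometric generic fiber.

\begin{prop}\label{wp}
Assume $(\dagger)$. Let $\Gamma$ be a $\bQ$-divisor on $W$ with smooth support and coefficients in $[0,1)$. If $(K_W+\Gamma)|_{W_\eta}$ is $\bQ$-linearly equivalent to an effective divisor, then
\[
\deg(K_W+\Gamma)\geq-\lambda(Z).
\]
\end{prop}

\begin{proof}
\emph{Step 1: a regular model of the generic fiber.}
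It suffices to prove the inequality after decreasing $\Gamma$, so we drop its vertical part. We construct a birational morphism $W_\eta\to V$ to a regular projective scheme, such that $K_V+\Gamma_V$ is nef and $\Gamma_V$ has multiplicity less than one at every point. If $W_\eta$ is a curve, we take $V=W_\eta$.

If $W_\eta$ is a surface, let $P+N$ be the Zariski decomposition of $(K_W+\Gamma)|_{W_\eta}$. Subtract from both $\Gamma$ and $N$ their componentwise minimum, so that they share no component. If $N\neq0$, some component $C$ of $N$ has $(K_W+\Gamma)\cdot C<0$ and $C^2<0$. Then
\[
0\leq\Gamma\cdot C<-K_W\cdot C .
\]
So $C$ is an exceptional curve of the first kind, and it contracts to a regular point \cite[Theorem 27.1]{Lip}. The image of $\Gamma$ has multiplicity $(\Gamma\cdot C)/(-K_W\cdot C)<1$ at that point. Repeating this contracts exactly the support of $N$, and gives $V$.

Add to $\Gamma_V$ a small multiple of a fixed effective ample divisor, and then raise the coefficients slightly. We obtain $\Gamma'_V$, with all multiplicities less than one, such that $D_V=K_V+\Gamma'_V$ is ample and $a\Gamma'_V$ is integral for some $a$ prime to $p$. Let $\Gamma'$ be the closure in $W$ of its strict transform, and put $D=K_W+\Gamma'$.

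The perturbation can be made arbitrarily small, so it suffices to show that $\deg D\geq-\lambda(Z)$. For a small perturbation, $D|_{W_\eta}$ is the pull-back of $D_V$ plus an effective exceptional divisor. So, for multiples $m$ of $a$, the bundle $\cG_m=g_*\cO_W(mD)$ has generic stalk $H^0(V,mD_V)$.

\smallskip
\emph{Step 2: the trace maps.}
Let $q=p^e\equiv1\pmod a$. Since $\Gamma'\geq0$, the trace of the absolute Frobenius gives a map $F^e_*\cO_W((1-q)D)\to\cO_W$. Twisting and pushing forward, we get
\begin{equation}\label{trace}
F^e_*\cG_{q(m-1)+1}\to\cG_m .
\end{equation}
On generic stalks this is the map on sections induced by $F^e_*\cO_V((1-q)D_V)\to\cO_V$. The latter map of sheaves is surjective by Fedder's criterion. Indeed, a local equation of $(q-1)\Gamma'_V$ has order less than $q$, so it does not lie in $\mathfrak m^{[q]}$.

Fix one such $q=q_0>1$. By Serre vanishing for the kernel, \eqref{trace} is generically surjective for $q=q_0$ and all large multiples $m$ of $a$. By composition, the same holds, for the same $m$, whenever $q$ is a power of $q_0$.

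\smallskip
\emph{Step 3: slopes.}
Fix such an $m$ with $mD_V$ very ample, and put $b=\Lmin(\cG_m)$. The multiplication $\cG_m\otimes\cG_l\to\cG_{m+l}$ is generically surjective for all large multiples $l$ of $a$. Hence $\Lmin(\cG_l)\geq lb/m-O(1)$. From \eqref{trace} we get
\[
b\ \geq\ \frac1q\,\Lmin(\cG_{q(m-1)+1})-\ell(Z^{1/q}\to Z).
\]
Letting $q\to\infty$ gives $b\geq(m-1)b/m-\lambda(Z)$, that is, $b\geq-m\lambda(Z)$. By $(\dagger)$ we have $b\leq m\deg D$, and the proposition follows.
\end{proof}

We now check $(\dagger)$ in the cases we need. Let $Y$ be a normal projective threefold whose degree is defined by an ample divisor, and let $Y\dashrightarrow W$ be a dominant rational map. Define degrees on $W$ and $Z$ by pulling divisors back to $Y$. Up to a constant, they are intersection numbers with a general complete intersection curve in $Y$. In particular, if $Z$ is a surface, its degree is given by a nonzero nef $\bQ$-divisor.

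\begin{lem}\label{dagger}
Condition $(\dagger)$ holds in each of the following cases.
\begin{enumerate}
\item $Z$ is a curve.
\item $Z$ is a surface, $(Y,K_0)$ is as in Theorem \ref{tower}, the field $K_0$ is a purely inseparable extension of $k(Z)$, and no prime divisor of $Y$ maps to a point of $Z$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\cG=g_*\cO_W(D)$. In case (1), pull the nonzero map $g^*\cG\to\cO_W(D)$ back to a general complete intersection curve in $Y$. This gives $(\dagger)$, because strong semistability is preserved by finite morphisms of curves.

In case (2), let $Z_0$ be the normalization of $Z$ in $K_0$, and let $D_Y$ be the pull-back of $D$ to $Y$. The image of $\cG_\eta\otimes_{k(Z)}K_0\to k(Y)$ defines a nonzero quotient bundle $Q$ of the pull-back of $\cG$ to $Z_0$.

The map $Y\dashrightarrow Z_0$ factors through $Y^{[e]}$ and sends no divisor to a point. So bundles on $Z_0$ pull back to bundles of the same degree on $Y^{[e]}$. By adjunction, the pull-back of $\cG$ to $Y^{[e]}$ maps to $\rho_{e*}\cO_Y(D_Y)$, and this map factors through the pull-back of $Q$. By Theorem \ref{tower}(3), the induced map is injective for $e\gg0$. By Theorem \ref{tower}(4),
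\[
\Lmin(\cG)\leq\frac{\deg Q}{\rk Q}\leq\Lmax(\rho_{e*}\cO_Y(D_Y))\leq\deg D. \qedhere
\]
\end{proof}

The last condition in (2) can always be achieved by blowing up $Z$. Indeed, only finitely many prime divisors of $Y$ map to points, and their valuations restrict to divisorial valuations of $k(Z)$. We call a smooth projective model $Z$ \emph{adapted} if it is a curve or satisfies this condition.

\section{Proof of the main theorem}\label{s-main}

We first determine the fibers in Theorem \ref{tower}. This needs no assumption on the singularities of $X$.

\begin{prop}\label{fibers}
Let $(Y,K_0)$ be as in Theorem \ref{tower}, with $n=3$. For $e\gg0$, the extension $k(Y_e)/K_0^{1/p^e}$ has a smooth projective model $V$ that is geometrically rational.
\end{prop}

\begin{proof}
Since $r\leq2$, there is a smooth projective model over the perfect closure of $K_0$. It descends to a model $V$ over $K_0^{1/p^e}$ for $e\gg0$. Let $Z_0$ be an adapted model of $K_0$, and put $Z_e=Z_0^{1/p^e}$. By Lemma \ref{lambda}, $\lambda(Z_e)\to0$.

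Suppose that $\kappa(V)\geq0$. Let $W$ be a resolution of $Y_e$ with a morphism to $Z_e$. The regular models $W_\eta$ and $V$ have the same plurigenera. So Lemma \ref{dagger} and Proposition \ref{wp} give
\[
-\delta(Y_e)=\deg K_W\geq-\lambda(Z_e).
\]
This is impossible for large $e$, because $\liminf_e\delta(Y_e)>0$ by Theorem \ref{tower}(2). Hence $V$ is geometrically $\bP^1$ or a birationally ruled surface.

Suppose that $V$ is geometrically an irrational ruled surface. For $e\gg0$, its Albanese fibration is a separable morphism onto a smooth curve of positive genus over $K_0^{1/p^e}$. Let $S\to Z_e$ be a smooth projective surface with this curve as generic fiber. The map $Y_e\dashrightarrow S$ is separable, so the pull-back of $\Omega_S$ is a rank two subsheaf of $\Omega_{Y_e}$. Applying Lemma \ref{dagger}(1) and Proposition \ref{wp} to $S\to Z_e$, we get
\[
-\lambda(Z_e)\leq\deg K_S\leq-\mu_2(Y_e)-\mu_3(Y_e).
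\]
As $r=2$, this again contradicts Theorem \ref{tower}(2) for large $e$.
\end{proof}

From now on $(X,\Delta)$ is as in Theorem \ref{main}, and we put $L=-(K_X+\Delta)$. An ample divisor $H$ defines a degree on $X$, and $\delta(X)\geq L\cdot H^2>0$. The klt condition is used only in the next proposition.

\begin{prop}\label{base}
\begin{enumerate}
\item If $X\dashrightarrow Z$ is a dominant rational map to a smooth projective curve, then $Z\cong\bP^1$.
\item If $(Y,K_0)$ is as in Theorem \ref{tower} with $r=1$, then some finite purely inseparable extension of $K_0$ is a rational function field over $k$.
\end{enumerate}
\end{prop}

\begin{proof}
In case (2), let $Z$ be an adapted model of $K_0\cap k(X)$. Note that $K_0$ is purely inseparable over this field. We first show that $\lambda(Z)>0$ in both cases.

Take a log resolution $\pi:W_0\to X$ with a morphism $g_0:W_0\to Z$, and write $K_{W_0}+\Delta_0=\pi^*(K_X+\Delta)$. Since $L$ is nef and big, we can choose $\pi$ together with an effective $\bQ$-divisor $G$ such that $\Supp\Delta_0\cup\Supp G$ has simple normal crossings and $\pi^*L-tG$ is ample for all small $t>0$. Fix a rational $t$ for which the coefficients of $\Delta_0+tG$ are less than one.

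Let $H_Z$ be ample on $Z$. For a small rational $\epsilon>0$, the divisor $\pi^*L-tG-\epsilon g_0^*H_Z$ is ample. Represent it by a small multiple $A$ of a general very ample divisor. Then $\Gamma_0=\Delta_0+tG+A$ has simple normal crossings and coefficients less than one, and
\[
K_{W_0}+\Gamma_0\sim_\bQ-\epsilon g_0^*H_Z .
\]
Blowing up strata, we can make the components with positive coefficient in the crepant pull-back of $\Gamma_0$ disjoint \cite[Proposition 2.36]{KM}. This gives $g:W\to Z$ and
\[
K_W+\Gamma\sim_\bQ E-\epsilon g^*H_Z .
\]
Here $\Gamma$ is as in Proposition \ref{wp}, and $E$ is effective. Since $\Delta\geq0$, the divisor $E$ is exceptional over $X$, so $\deg E=0$. By Lemma \ref{dagger} and Proposition \ref{wp},
\[
\lambda(Z)\geq-\deg(K_W+\Gamma)=\epsilon\deg H_Z>0 .
\]

By Lemma \ref{lambda}, some cover $Z'$ of $Z$ has $\delta(Z')>0$. If $Z$ is a curve, then $Z'$ has genus zero, and so does $Z$. This proves (1).

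If $Z$ is a surface, then the canonical divisor of a resolution of $Z'$ is negative on a nef class. By the classification of surfaces, $Z'$ is birational to $T\times\bP^1$ for a curve $T$. For some $q$, the field $k(T)^q$ lies in $k(X)$. So $T$ is rational by (1), and hence so is $Z'$. For $q\gg0$, the rational function field $k(Z')^{1/q}$ contains $K_0$.
\end{proof}

We also use the following result.

\begin{thm}[{\cite[Theorem 0.5]{GLP}}]\label{src}
Let $W\to Z$ be a surjective morphism of smooth projective varieties. Assume that $Z$ is separably rationally connected, and that the geometric generic fiber is smooth, irreducible and separably rationally connected. Then $W$ is separably rationally connected.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main-cover}]
Apply Theorem \ref{tower} to $X$. If some cover has $\mu_3>0$, then Lemma \ref{curve} finishes the proof.

Otherwise we have a pair $(Y,K_0)$ with $r=1$ or $r=2$. In both cases $K_0$ has a finite purely inseparable extension $K_1$ that is a rational function field. For $r=1$ this is Proposition \ref{base}(2). For $r=2$ it follows from Proposition \ref{base}(1), applied to a subfield $K_0^q\subset k(X)$.

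Replacing $K_1$ by $K_1^{1/q}$, we may assume that it contains $K_0^{1/p^e}$, with $e$ as in Proposition \ref{fibers}. Then $k(Y)\cdot K_1$ is purely inseparable over $k(X)$, and it is the function field of the smooth, geometrically rational variety $V_{K_1}$.

Extend $V_{K_1}$ to a projective variety over $\bP^{3-r}$, and resolve it without changing the regular locus. By Theorem \ref{src}, the resulting threefold is separably rationally connected. This property is birational, so after a further resolution we may assume that the threefold has a morphism to $X$. It carries a rational curve on which the tangent bundle is ample \cite[IV.3.7]{Kol}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Y\to X$ be as in Theorem \ref{main-cover}. By Theorem \ref{jets}, $Y$ is $m$-rationally connected for every $m$. Hence so is $X$.
\end{proof}

\end{document}
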